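\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemme}{Lemma}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{Rmq}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\pa}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\inn}{\mathrm{in}}
\DeclareMathOperator{\dv}{div}

\title[Loss of continuity for the IPM equation]{Finite-time loss of continuity for smooth solutions\\ to the three-dimensional IPM equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

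\begin{document}

\begin{abstract}
We prove that smooth solutions to the unforced Incompressible Porous Media equation (IPM) in $\R^3$ can become discontinuous in finite time. The initial density can be taken in $H^\infty(\R^3)$, or arbitrarily close to the unstable linear stratification in any Sobolev norm. Up to the singular time the velocity is bounded and the pressure gradient is continuous, but a continuum of fluid particles meets at one point. In the finite-energy case these particles carry all but an arbitrarily small fraction of the range of the density. Earlier blow-up theorems for smooth finite-energy data concern the derivatives of the density.

The proof uses a nonlinear mechanism which moves almost the whole density contrast of a layer into a much thinner, transversal layer. This step is repeated infinitely often.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

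In three space dimensions, and with all physical constants equal to one, the Incompressible Porous Media equation reads
\begin{equation}\label{IPM}\tag{IPM}
\begin{cases}
\pa_t\rho+u\cdot\nabla\rho=0,\\
u=-\nabla p-\rho e_3,\qquad\text{(Darcy law)}\\
\dv u=0.
\end{cases}
\end{equation}
Here $\rho$ is the density, $u$ the velocity and $p$ the pressure. We consider densities of the form $\rho=\varrho(x_3)+\rho'$, where $\varrho$ is affine and $\rho'(t)\in H^\infty(\R^3)=\bigcap_N H^N(\R^3)$. The velocity is then $u=\cU\rho:=-\mathbb P(\rho'e_3)$, with $\mathbb P$ the Leray projector. The local well-posedness theory is classical, see \cite{CGO}.

The behavior near stratified states is by now well understood in two dimensions. Elgindi \cite{Elgindi} proved that the decreasing linear profile is asymptotically stable. Bianchini, Crin-Barat and Paicu \cite{BCP} lowered the required regularity to $s>3$, and the range $s>2$ was reached in \cite{BJPW,BCSW,LiLi}. This range is sharp \cite{BCM}. Instability and the growth of small scales are studied in \cite{KY,BMN}.

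Away from the stable regime, smooth solutions may break down. C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} constructed a singularity in the presence of a source which is smooth in space, and Alp\"oge, Buckmaster and Coiculescu \cite{ABC} made the source smooth in space and time. Zheng \cite{Zheng} and Dai \cite{Dai} then removed the source. These theorems assert that $\nabla\rho$ blows up. In \cite{ABC,Zheng} the density converges at the singular time in $C^\alpha$ for every $\alpha<1$.

This leaves open an older question about scalars carried by incompressible flows: \emph{can two different level sets of a smooth solution touch in finite time?} Several forms of such a collapse have been excluded \cite{CF,CFL,CG}. We show that for \eqref{IPM} in $\R^3$ the answer is yes.

\subsection{A Lagrangian formulation}
The Darcy law gives
\begin{equation}\label{hess}
\nabla^2p=-\nabla u-e_3\otimes\nabla\rho,\qquad \Delta p=-\pa_3\rho .
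\end{equation}
Let $\bar\rho$ be a solution with flow $X$, and put $r=\bar\rho\circ X$, $g=\nabla X^T\nabla X$ and $Z=X_3$. Write a second solution as $\rho\circ X=r+\theta$, $(u-\bar u)\circ X=\nabla X\,v$, $(p-\bar p)\circ X=q$. Then
\begin{equation}\label{lag}
\pa_t\theta+v\cdot\nabla(r+\theta)=0,\qquad gv+\nabla q+\theta\nabla Z=0,\qquad \dv v=0 .
\end{equation}
By \eqref{hess} we have, as quadratic forms,
\begin{equation}\label{defH}
\cH:=-\tfrac12\pa_tg-\nabla r\otimes\nabla Z=\nabla X^T(\nabla^2\bar p\circ X)\nabla X .
\end{equation}
A lower bound on $\cH$ controls the linearization of \eqref{lag} forward in time, and an upper bound controls it backward in time. We use both facts.

The backward estimate is taken from \cite{Zheng,Dai}, who adapted an idea from the Euler construction \cite{OpenAI}. We also follow these works in placing the steep part of a profile on the favorable side of the Hessian, and in truncating an expansion at very high order. The use of an infinite sequence of layers comes from \cite{CMZ}.

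\subsection{Formal description of the mechanism}\label{sec:formal}
In the constructions just quoted, each new layer is a wave of small amplitude on top of the previous one. To produce a discontinuity, we need the new layer to inherit almost the full contrast of the old one.

Consider a plane layer $\bar\rho=f(s)$, $s=n\cdot x$, with $n_3=\vartheta>0$ and $f(s)=s$ for $|s|\le c$. Cut it with a vertical slab of width $w\ll1$ which contains the direction $n$. Such a slab hardly changes the pressure. This is the thin finger approximation, see \cite{Wooding,MO}. In the time $\tau=\vartheta t$, each plane of the slab then evolves by
\[
\pa_\tau\rho+(f(s)-\rho)\,\pa_s\rho=0 .
\]
Backward in time, every increasing profile which agrees with $f$ for $|s|\ge c$ relaxes to $f$ like $e^\tau$. So, starting from an exponentially small perturbation, one plane can bring the heaviest fluid to $s=0$ while a neighboring plane brings the lightest. The distance $h$ between these two planes may be much smaller than $w$. Between them lies a new layer, of thickness $h$ and of contrast almost $2c$.

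We tilt the slab by an angle $\beta$ slightly larger than $w$, so that the heavy side of the new layer lies on top. This makes the new layer unstable, at a rate $\beta\vartheta/h$ so large that the rest of the flow is frozen in comparison, and the step can be repeated. It also gives the steep part of the solution the sign which is harmless backward in time. The flanks of the slab have the opposite sign, but their rate is only $\beta\vartheta/w$. All the steps end at the same time.

\section{Main results}

\begin{Thm}[Loss of continuity]\label{Thm:main}
For every $0<\delta<1$ there exist $T>0$, $x_*\in\R^3$ and a solution $\rho\in C([0,T);H^\infty(\R^3))$ to \eqref{IPM} with $\|\rho(0)\|_{L^\infty}\le1+\delta$ such that the following holds.
\begin{enumerate}
\item[(i)] The velocity is bounded on $[0,T)\times\R^3$. The density extends continuously to $([0,T]\times\R^3)\setminus\{(T,x_*)\}$, and $\nabla p$ extends continuously to $[0,T]\times\R^3$.
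\item[(ii)] In every punctured neighborhood of $x_*$, the function $\rho(T,\cdot)$ takes all the values in $[-1+\delta,1-\delta]$.
\item[(iii)] For every $\lambda\in[-1+\delta,1-\delta]$, some fluid particle of density $\lambda$ converges to $x_*$ as $t\uparrow T$.
\end{enumerate}
\end{Thm}

\begin{Thm}[Perturbations of a stratified state]\label{Thm:strat}
For every $0<\delta<1$ and $N\in\mathbb N$ there exist $T>0$, $x_*\in\R^3$ and a solution to \eqref{IPM} with $\rho-x_3\in C([0,T);H^\infty(\R^3))$ and $\|\rho(0)-x_3\|_{H^N}\le\delta$ for which {\rm(i)}, {\rm(ii)} and {\rm(iii)} hold.
\end{Thm}

\begin{Rmq}[On the strength of the singularity]
No modulus of continuity persists up to time $T$. In particular, every norm $C^\alpha$ with $\alpha>0$ and $H^s$ with $s>3/2$ blows up. Since the range of $\rho$ is conserved, the size of the discontinuity in Theorem \ref{Thm:main} is optimal up to $\delta$.
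\end{Rmq}

\begin{Rmq}[Comparison with the absence of sharp fronts]
The results \cite{CF,CFL,CG} exclude a collapse along a front or a tube of fixed extent when the velocity is under control. Here the velocity is bounded, but the collapse takes place at a single point.
\end{Rmq}

\begin{Rmq}[On the stable stratification]
If $\rho$ is a solution, so is $-\rho(T-t,x)$. Theorem \ref{Thm:strat} therefore gives a discontinuous perturbation of the stable state $-x_3$ which is smooth for $0<t\le T$ and small in $H^N$ at time $T$.
\end{Rmq}

\begin{Rmq}[On the dimension]
Each slab must be nearly vertical, transversal to the previous layer, and tangent to the flow in that layer. This requires three dimensions, and the proof does not cover the planar equation. We make no claim about the stability of the singularity.
\end{Rmq}

\section{Analytic classes and linear estimates}

\subsection{Notation}
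The letter $C$ denotes absolute constants, and $Q\ge2$. Multi-indices refer to space variables, and bounds are uniform in time. For $M\le\infty$ we set
\[
\|F\|_{\sigma,M,E}=\sum_{|\alpha|\le M}\frac{\sigma^{|\alpha|}}{\alpha!}\|\pa^\alpha F\|_E,
\qquad |F|_\sigma=\|F\|_{\sigma,\infty,H^2}.
\]
By the Leibniz rule these norms obey the product laws of $E$. We write $F\in\cA_M(Q)$ if $|\pa^\alpha F|\le Q^{1+|\alpha|}\alpha!$ for $|\alpha|\le M$, and $\cA=\cA_\infty$. Given a large parameter $P$, we call $F$ \emph{tame} if $F\in\cA_M((PM)^C)$ for all $M\ge1$. The rules for compositions, inverses and flows are collected in Appendix \ref{sec:tool}.

A density $\rho$ is \emph{$Q$-controlled} on an interval $I$ if $|I|\le Q$, if $u=\cU\rho$ and $\nabla\rho$ belong to $\cA(Q)$, and if the flow of $u$ satisfies $|\nabla X_{t,t'}|\le Q$ for all $t,t'\in I$. We also put
\[
E(\rho,I)=\int_I\|(\nabla^2p)_+\|_{L^\infty}\,dt,
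\]
where $(\cdot)_+$ is the positive part of a symmetric matrix.

\subsection{The linearized system}

\begin{Lemme}[Linear estimate]\label{lem:lin}
Let $I=[t_0,t_1]$ with $|I|\le Q$. Let $g$ be symmetric positive definite, let $r$ be independent of time, and let $g,g^{-1},\nabla r,\nabla Z\in\cA(Q)$. Assume that the form $\cH$ defined by the first equality in \eqref{defH} satisfies $\cH\ge-\ell(t)g$ with $\ell\ge0$. For $\sigma\in(0,Q^{-C}]^3$ and $M\le\infty$ put
\[
\mathfrak N(F)=\sum_{|\alpha|\le M}\frac{\sigma^\alpha}{\alpha!}\sup_{t\in I}e^{-\int_{t_0}^t\ell}\,\|\pa^\alpha F(t)\|_{L^2}.
\]
Then the solution to
\begin{equation}\label{lin}
\pa_t\theta+v\cdot\nabla r=F_1,\qquad gv+\nabla q+\theta\nabla Z=F_2,\qquad\dv v=0,\qquad\theta(t_0)=\theta_0
\end{equation}
satisfies $\mathfrak N(\theta,v,\nabla q)\le Q^C\,\mathfrak N(\theta_0,F_1,F_2)$. The same holds with $H^2$ in place of $L^2$. If instead $\cH\le\ell(t)g$, the corresponding estimates hold backward from $t_1$.
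\end{Lemme}

\begin{proof}
The second and third equations determine $(v,\nabla q)$, with $L^2$ norm at most $Q^C\|(\theta,F_2)\|_{L^2}$. So \eqref{lin} is a linear ODE in each Sobolev space. The field $\zeta=\int_{t_0}^tv$ is divergence free, and $\theta=\theta_0+\int_{t_0}^tF_1-\zeta\cdot\nabla r$. Pairing the second equation with $\zeta$ gives
\begin{equation}\label{energy}
\frac12\frac d{dt}\int g\zeta\cdot\zeta=-\int\cH\zeta\cdot\zeta+\int\zeta\cdot\Big(F_2-\Big(\theta_0+\int_{t_0}^tF_1\Big)\nabla Z\Big).
\end{equation}
The Gronwall lemma yields the case $M=0$. Now apply $\pa^\alpha$ to \eqref{lin} and treat the commutators as sources. Each of them has a derivative on a coefficient, so together they contribute at most $Q^C|\sigma|\,\mathfrak N(\theta,v)$, which is absorbed. The case $M=2$ gives the basic estimate in $H^2$, and the same absorption can be repeated from there. The last statement follows by changing the signs of $t,v,q$ and $Z$.
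\end{proof}

\subsection{Backward stability}

\begin{Prop}\label{Prop:stab}
There is an absolute constant $C_0\ge1$ with the following property. Let $\bar\rho$ be $Q$-controlled on $I=[t_0,t_1]$, with $E(\bar\rho,I)\le E$, and let $F=\pa_t\bar\rho+\bar u\cdot\nabla\bar\rho$. Assume that
\[
\sup_I|F|_{1/Q}+|\phi|_{1/Q}\le\delta\le(Qe^E)^{-C_0}.
\]
Then the solution to \eqref{IPM} with $\rho(t_1)=\bar\rho(t_1)+\phi$ exists on $I$, is $Q^{C_0}$-controlled, and satisfies
$|\rho-\bar\rho|_{Q^{-C_0}}+\|\rho-\bar\rho\|_{H^4}\le\delta^{1/2}$.
\end{Prop}

\begin{proof}
Let $X=X_{t,t_1}$ be the flow of $\bar u$, let $r=\bar\rho(t_1)$, and let $R=\bar\rho\circ X-r=\int_{t_1}^tF\circ X$. By Lemmas \ref{lem:comp} and \ref{lem:flow}, $(\nabla X)^{\pm1}\in\cA(Q^C)$ and $|R|_{\sigma_0}\le Q^C\delta$ with $\sigma_0=Q^{-C}$. The unknown $\theta=\rho\circ X-r$ has to solve \eqref{lin} with $F_1=-v\cdot\nabla\theta$, $F_2=R\nabla Z$ and $\theta(t_1)=\phi$. The form $\cH$ differs from the right-hand side of \eqref{defH} by $\nabla R\otimes\nabla Z$. Hence Lemma \ref{lem:lin} applies backward with $\int\ell\le E+1$.

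We look for $(\theta,v)=\sum_{j\ge1}(\theta_j,v_j)$. The first term solves the linear problem with data $\phi$ and source $F_2$. For $j\ge2$, the data vanish and the only source is $F_1=-\sum_{0<i<j}v_i\cdot\nabla\theta_{j-i}$. With $\Lambda=Q^Ce^E$ and $\sigma<\sigma_0$, the Duhamel formula gives
\[
|(\theta_1,v_1)|_{\sigma_0}\le\Lambda\delta,\qquad
|(\theta_j,v_j)(t)|_\sigma\le\Lambda\int_t^{t_1}\sum_{0<i<j}|v_i|_\sigma|\nabla\theta_{j-i}|_\sigma .
\]
We use $|\nabla\theta_i|_\sigma\le C|\theta_i|_{\sigma'}/(\sigma'-\sigma)$ with $\sigma'-\sigma=(\sigma_0-\sigma)/i$, and $\sum_ii^{-2}(j-i)^{-2}\le Cj^{-2}$. By induction,
\[
|(\theta_j,v_j)(t)|_\sigma\le\frac{\Lambda\delta}{j^2}\Big(\frac{C\Lambda^2\delta\,(t_1-t)}{\sigma_0-\sigma}\Big)^{j-1}.
\]
For $C_0$ large the series converges and $|\theta|_{\sigma_0/2}\le2\Lambda\delta$. We conclude by composing with $X^{-1}$. The bound on the new flow follows from Lemma \ref{lem:flow}.
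\end{proof}

\section{From one layer to the next}\label{sec:step}

Let $A$ be a large absolute constant, fixed below. To a large number $L$ we associate
\[
P=L^{4C_0},\qquad \epsilon=\frac1{\log P},\qquad w=P^{-A},\qquad L^+=w^{-1/2},\qquad h=(w^+)^6,
\]
where $P^+$ and $w^+$ are the parameters associated to $L^+$. Note that $P^+=w^{-2C_0}$ and $\log(1/h)\le CA^2\log L$.

\begin{Def}
Let $0<c\le1$. A solution $\bar\rho$ to \eqref{IPM} is an $(L,c)$-layer if there is a unit vector $n$ with $\vartheta=n_3>0$ such that, on the window $I=[-L/\vartheta,0]$:
\begin{enumerate}
\item[(L1)] $\bar\rho$ is $P$-controlled, so that in particular $\vartheta\ge L/P$;
\item[(L2)] $\nabla^2\bar p\ge-\vartheta(1+1/L)$ in the whole space;
\item[(L3)] $|\nabla\bar\rho\times n|+|\nabla\bar u+(e_3-\vartheta n)\otimes\nabla\bar\rho|\le w^5$ for $|x|\le P^4$;
\item[(L4)] the profile $f(s)=\bar\rho(0,sn)$ satisfies $|f'-1|+|f''|\le1/L$ on $[-c,c]$.
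\end{enumerate}
\end{Def}

\begin{Prop}\label{Prop:step}
There are absolute constants $A$ and $L_*$ with the following property. Let $\bar\rho$ be an $(L,c)$-layer with $L\ge L_*$ and $c\ge1/2$. Then there exist a solution $\rho^+$ on $I$, a point $|x^+|\le P^3$ and a length $H\in[h/2,2h]$ such that:
\begin{enumerate}
\item[(a)] $\rho^+(Ht,x^++Hx)$ is an $(L^+,c-4\epsilon)$-layer, and $|\rho^+(0,x^+)-\bar\rho(0,0)|\le3\epsilon$.
\item[(b)] With $Q=\exp(L^{1/4})$, the solution $\rho^+$ is $Q$-controlled on $I$, and
\[
E(\rho^+,I)\le(L^+)^{1/4},\qquad|(\rho^+-\bar\rho)(-L/\vartheta)|_{1/Q}\le e^{-L/2}.
\]
\item[(c)] For each $t\in I$, we have $|\nabla p^+-\nabla\bar p|\le w^{1/2}$ everywhere, and $|\rho^+-\bar\rho|\le w^{1/2}$ outside a subset of $\{|x|\le P^3\}$ of measure at most $w^{1/2}$.
\end{enumerate}
\end{Prop}

The proof is divided into five steps. It involves a tilt $\beta\in(0,w^{3/4}]$ and an order of approximation $K\in\mathbb N$. \emph{The letter $B$ stands for $(PK)^C$, and no exponent $C$ depends on $\beta$, $K$ or $A$.} In Step III we choose $\beta=P^{C_1+2}w$, and in Step IV we choose $K=\lceil P^{C_2+1}\rceil\ge P$, where $C_1,C_2$ are absolute. After that, $A$ is fixed so large that $\beta\le w^{3/4}$ and that each of the finitely many quantities $B$ is at most $w^{-1/100}$. The constant $L_*$ is chosen last.

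\subsection{I. Coordinates and leading order}

\subsubsection*{Coordinates following the layer}
Complete $n$ to an orthonormal basis $(n,m,l)$ with $e_3=\vartheta n+\mu m$ and $\mu\ge0$. For $\xi=(\xi',y)=(s,z,y)$ and $\tau=\vartheta t\in[-L,0]$, let $X(\tau,\xi)$ be the trajectory of $\bar u$ with
\[
X(0,\xi)=s(n-\beta l)+\vartheta^{-1}z\,m+y\,l .
\]
A prime on a vector or on an operator refers to the components $(s,z)$. We put $r=\bar\rho\circ X$, $g=\nabla X^T\nabla X$ and $Z=X_3/\vartheta$, and we divide the unknowns $v,q$ by $\vartheta$. Then \eqref{lag} holds in the time $\tau$. By (L1), (L2) and Lemma \ref{lem:flow},
\begin{equation}\label{coef}
(\nabla X)^{\pm1},\ \nabla r\in\cA(P^C),\qquad\cH\ge-(1+1/L)\,g .
\end{equation}

Let $\bar X$ be the flow of $\bar u$ from time $0$. Trajectories with $|x|\le P^3$ stay in the ball of (L3), and $\nabla\bar X^T(\nabla\bar\rho\circ\bar X)=\nabla\bar\rho(0)$. Hence, for $|x|\le P^3$,
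\[
\nabla\bar X=\mathrm{Id}-t\mu\,m\otimes\nabla\bar\rho(0)+O(w^4),\qquad\bar\rho(0,x)=f(n\cdot x)+O(w^4).
\]
Let $X^0=s(n-\beta l)+\vartheta^{-1}(z-\mu\tau f(s))m+y\,l$. By Lemma \ref{lem:int},
\begin{equation}\label{model}
w^{-2}\nabla(X-X^0)\ \text{ and }\ w^{-2}\nabla(r-f(s))\ \text{ are tame on }\{|s|\le2,\ |z|\le2P,\ |y|\le1\}.
\end{equation}

\subsubsection*{A material foliation}
We describe the perturbed flow by material surfaces $y=Y(\tau,\xi',a)=a+\eta$, which we call leaves. As with the isopycnal coordinates used in \cite{BCSW}, this removes the transport across the leaves. Let $\Phi=(\xi',Y)$, and set
\[
\mathsf N=\begin{pmatrix}\mathrm{Id}&0\\ \nabla'\eta^T&1\end{pmatrix},\qquad
G=\mathsf N^T(g\circ\Phi)\mathsf N,\qquad\bz=\mathsf N^T(\nabla Z\circ\Phi),\qquad\br=\mathsf N^T(\nabla r\circ\Phi).
\]
From now on all unknowns are functions of $(\tau,\xi',a)$, and the velocity in \eqref{lag} is written as $\mathsf Nv$ with $v=(v',V)$. With $J=\pa_aY$, the system becomes
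\begin{gather}
(Gv+\theta\bz)'+\nabla'q=0,\qquad J(Gv+\theta\bz)_y+\pa_aq=0,\qquad\dv'(Jv')+\pa_aV=0,\label{fol1}\\
\pa_\tau\theta+v'\cdot\nabla'\theta+v\cdot\br=0,\qquad\pa_\tau\eta=V,\qquad\pa_\tau J+\dv'(Jv')=0.\label{fol2}
\end{gather}
We treat $J$ as an independent unknown, since these equations propagate the identity $J=\pa_aY$.

Let $G'$ be the upper $2\times2$ block of $G$. We define $b=(G')^{-1}\bz'$, and we write $\bar b$ for its value when $\eta=0$. The vector $\vartheta\nabla X\,\mathsf N(b,0)$ is the orthogonal projection of $e_3$ onto the leaf. For $X=X^0$ and $\eta=0$ this projection is $\vartheta(1+\beta^2)^{-1}(n-\beta l)+\mu m$. Since $\beta^2\le w$, we obtain on the set in \eqref{model} that
\begin{equation}\label{b0}
w^{-1}(\bar b-b^0)\ \text{ is tame},\qquad b^0:=\big(1,\ \mu(1+\tau f'(s))\big).
\end{equation}

\subsubsection*{The leading order}
Fix an even Gevrey function $0\le\chi\le1$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Mollifying piecewise linear functions at scale $\epsilon/2$, we get tame functions $\psi$ and $\kappa$ with
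\begin{gather*}
0\le\psi\le\psi(0)=1,\qquad\operatorname{supp}\psi\subset[-c,c],\qquad|\psi'|\le(c-\epsilon)^{-1},\\
0\le\kappa'\le1,\qquad\kappa(\alpha)=\alpha\ \text{ for }|\alpha|\le c-3\epsilon,\qquad\kappa'(\alpha)=0\ \text{ for }|\alpha|\ge c-2\epsilon .
\end{gather*}
Put $\lambda(\xi')=\psi(s)\chi(z/P)$ and
\[
\Theta_0=\kappa(a/h)\,\chi(a/w)\,\lambda(\xi'),\qquad\cB=\{|s|\le c,\ |z|\le P,\ |a|\le w\}.
\]
With $v^0=-\theta^0b^0$, we solve backward in time
\begin{equation}\label{lead}
\pa_\tau\theta^0+v^0\cdot\nabla'(f+\theta^0)=0,\quad\pa_\tau J^0+\dv'(J^0v^0)=0,\quad(\theta^0,J^0)|_{\tau=0}=(\Theta_0,1).
\end{equation}
We write $D=(\pa_s,\pa_z,h\pa_a)$ and $\gamma^0=b^0\cdot\nabla'(f+\theta^0)$.

\begin{Lemme}\label{lem:lead}
The solution to \eqref{lead} is smooth on $[-L,0]$. The functions $e^{-\tau}\theta^0$ and $J^0-1$ are supported in $\cB$ and are tame in the variables $(\xi',a/h)$. Moreover $C^{-1}\le J^0\le C/\epsilon$, and on $\cB$
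\begin{equation}\label{leadb}
|Dv^0|+|\gamma^0-1|\le\ell(\tau):=\frac C\epsilon e^{\tau/2}+\frac1L,\qquad\pa_a\theta^0\ge-\frac{P^C}{w}e^\tau .
\end{equation}
In particular $\exp\int_{-L}^0\ell\le P^C$.
\end{Lemme}

\begin{proof}
The function $\rho_0=f+\Theta_0$ satisfies $\epsilon/2\le\pa_s\rho_0\le3$ on $[-c,c]$ and equals $f$ at $s=\pm c$. Also $|\pa_z\rho_0|\le C/P$. The characteristic from $(s,z,a)$ is $\Gamma_\tau=(S,z-\mu\tau\Theta,a)$, where
\[
\pa_\tau S=f(S)-\rho_0,\qquad S(0)=s,\qquad\Theta=\rho_0-f(S).
\]
Points outside $\cB$ do not move. For points of $\cB$, as $\tau$ decreases, $S$ moves monotonically towards the solution of $f(S)=\rho_0$ in $[-c,c]$. Thus (L4) applies along the trajectory, and
\[
\Theta=\mathcal E\,\Theta_0,\qquad\mathcal E(\tau)=\exp\int_0^\tau f'(S)\simeq e^\tau .
\]
The derivatives of $S$ with respect to its initial value and to the parameter $\rho_0$ are $\mathcal E$ and $\int_\tau^0\mathcal E(\tau)/\mathcal E(\tau')\,d\tau'\simeq1-e^\tau$. Therefore $\epsilon/C\le\pa_sS\le C$, $|\pa_zS|\le C/P$ and $|DS|\le C$. Since $|f''|\le1/L$, we also get $|D\Theta|\le Ce^\tau$ and $|\pa_z\Theta|\le Ce^\tau/P$.

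So, in the variables $(\xi',a/h)$, the map $\Gamma_\tau$ has bounded derivative, and its Jacobian is $\pa_sS+O(1/P)\in[\epsilon/C,C]$. It is the identity outside a compact set, hence a diffeomorphism. The solution is given by $\theta^0\circ\Gamma_\tau=\Theta$ and $J^0\circ\Gamma_\tau=1/\det\nabla\Gamma_\tau$. This yields $|D\theta^0|\le Ce^\tau/\epsilon$ and the first bound in \eqref{leadb}. Tameness follows from Lemma \ref{lem:flow}, applied to the backward flow of $(S,\rho_0)$, and from Lemma \ref{lem:comp}. Finally, $(\pa_\tau+v^0\cdot\nabla')\pa_a\theta^0=\gamma^0\pa_a\theta^0$ and $\pa_a\Theta_0\ge-C/w$, which gives the second bound.
\end{proof}

\subsection{II. Correction to high order}

We look for a solution to \eqref{fol1}--\eqref{fol2} of the form
\[
\theta=\theta^1+\theta^\inn,\quad\theta^\inn=\theta^0+\theta^2,\qquad v=v^1+v^\inn,\quad v^\inn=-\theta^\inn(b,0),\qquad J=J^0+J^1,
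\]
with $\theta^2$ supported in $\cB$. Since $(Gv^\inn+\theta^\inn\bz)'=0$, it suffices to solve the following four problems.

The first is the outer problem, in which $g,\nabla r,\nabla Z$ are evaluated at $(\xi',a)$:
\begin{equation}\label{outer}
\begin{gathered}
\pa_\tau\theta^1+v^1\cdot\nabla r=F_1,\qquad gv^1+\nabla q+\theta^1\nabla Z=F_2+E_2e_y,\\
\dv v^1=\dv'(F_3+E_3),
\end{gathered}
\end{equation}
where
\begin{align*}
F_1&=v^1\cdot(\nabla r-\br)-(v^1)'\cdot\nabla'\theta^1,\qquad F_3=-J^1(v^1)',\\
F_2&=(g-G)v^1+\theta^1(\nabla Z-\bz)-J^1(Gv^1+\theta^1\bz)_y\,e_y,\\
E_2&=-(J^0-1)(Gv^1+\theta^1\bz)_y-J(Gv^\inn+\theta^\inn\bz)_y,\\
E_3&=-(J^0-1)(v^1)'-J(v^\inn)'.
\end{align*}
The terms $F_i$ are quadratic in the corrections, and the terms $E_i$ are supported in the thin set $\cB$. The other three problems are
\begin{equation}\label{eta}
\eta=\int_0^a\big(J^0(-L,\xi',a')-1\big)\,da'+\int_{-L}^\tau V,
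\end{equation}
\begin{equation}\label{inner}
\begin{aligned}
(\pa_\tau+v^0\cdot\nabla'-\gamma^0)\theta^2={}&\theta^2\,b^0\cdot\nabla'\theta^2-(v^1)'\cdot\nabla'\theta^\inn\\
&+\theta^\inn\big[(b-b^0)\cdot\nabla'(f+\theta^\inn)+b\cdot(\br'-\nabla'f+\nabla'\theta^1)\big],
\end{aligned}
\end{equation}
\begin{equation}\label{J1}
\pa_\tau J^1+\dv'(J^1v^0)=-\dv'\big(J(v'-v^0)\big).
\end{equation}
The functions $\theta^1,\theta^2,J^1$ are required to vanish at $\tau=-L$.

\subsubsection*{Norms}
Let $\sigma(\tau)=\sigma_0\exp(-C\int_{-L}^\tau\ell)$, where $\sigma_0=(PK)^{-C}$ is small enough. Then $\sigma\ge1/B$. For $M\le12K$, and with $D^\alpha$ in place of $\pa^\alpha$, we set
\[
\|F\|_M=\sup_\tau\|F\|_{\sigma(\tau),M,L^\infty},\qquad[F]_M=\sup_\tau e^{-\tau}\|F\|_{\sigma(\tau),M,L^2\cap L^\infty}.
\]
We have $\|F\|_M\le[F]_M$ and $[FF']_M\le\|F\|_M[F']_M$. A derivative $D$ costs a factor $B$ and one unit of $M$, and tame functions satisfy $\|F\|_M\le B$.

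\begin{Lemme}[Outer estimate]\label{lem:outer}
For arbitrary sources $F_i$, and sources $E_i$ supported in $\cB$, the solution to \eqref{outer} satisfies
\[
[\theta^1,v^1]_{M-4}\le B\big([F_1,F_2,F_3]_M+w\,[E_2,E_3]_M\big).
\]
Moreover, at every point and for $\tau'\le\tau$,
\begin{equation}\label{point}
\exp\int_{\tau'}^\tau\bar b\cdot\nabla'r\le P^Ce^{\tau-\tau'}.
\end{equation}
\end{Lemme}

\begin{proof}
Let $\theta$ be the left-hand side of \eqref{point}, and let $\zeta=-\int_{\tau'}^\tau\theta\,(\bar b,0)$. Then $\theta=1-\zeta\cdot\nabla r$ and $(g\,\pa_\tau\zeta+\theta\nabla Z)\cdot\zeta=0$. So \eqref{energy} holds pointwise, with $\theta_0=1$ and no sources, and \eqref{point} follows from \eqref{coef}.

Put $\wt E_i=\chi(a)\int_{-\infty}^aE_i$ and $E_i^*=\chi'(a)\int_{-\infty}^aE_i$. Then $\pa_a\wt E_i=E_i+E_i^*$ and $[\wt E_i,E_i^*]_M\le Bw[E_i]_M$. The functions
\[
\theta^1,\qquad v^1-(F_3-E_3^*,\dv'\wt E_3),\qquad q-\wt E_2
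\]
solve \eqref{lin} with sources of the size stated in the lemma. For each $\tau$ we apply Lemma \ref{lem:lin} on $[-L,\tau]$ with the radii $\sigma(\tau)(1,1,h)$. By \eqref{coef}, its weight is comparable to $e^{\tau+L}$. Exchanging the sum and the supremum costs a factor $(M+1)^3$. This gives the $L^2$ part of the estimate for $\theta^1,v^1,\nabla'q$, with $M-1$ derivatives.

The equations \eqref{outer} now bound $\pa_a(\nabla'q,V)$ in $L^2+L^1_aL^2_{\xi'}$ with $M-2$ derivatives. Here the terms $E_i$ again gain a factor $w$. Hence $(\nabla'q,V)$ is bounded in $L^\infty_aL^2_{\xi'}$, and then in $L^\infty$ with $M-4$ derivatives. The tangential part of the second equation reads $(v^1)'=-\theta^1\bar b+R$, where $R$ is a combination of $\nabla'q$, $V$ and $F_2$. So $\pa_\tau\theta^1-(\bar b\cdot\nabla'r)\theta^1$ is bounded in $L^\infty$. We conclude with \eqref{point}, absorbing the commutators as in Lemma \ref{lem:lin}.
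\end{proof}

\begin{Lemme}[Transport estimate]\label{lem:transport}
Let $(\pa_\tau+v^0\cdot\nabla'-\gamma)F=R$ with $F(-L)=0$. Assume either that $\gamma=-\dv'v^0$, or that $\gamma=\gamma^0$ and $R$ is supported in $\cB$. Then $\|e^{-\tau}F\|_M\le P^C\|e^{-\tau}R\|_M$. In the second case $F$ is supported in $\cB$.
\end{Lemme}

\begin{proof}
The statement on the support holds because $v^0=0$ outside $\cB$. Apply $D^\alpha$, estimate along the characteristics, and sum with the weights $\sigma^{|\alpha|}/\alpha!$. For $\sigma_0$ small, Lemma \ref{lem:lead} gives $\sum_{1\le|\alpha|\le M}\sigma^{|\alpha|-1}\|D^\alpha v^0\|_{L^\infty}/\alpha!\le C\ell$. So the transport commutators contribute at most $C\ell\sum|\alpha|\sigma^{|\alpha|}\|D^\alpha F\|_{L^\infty}/\alpha!$, which is cancelled by the decrease of $\sigma$. On the support of $F$ we have $\gamma\le1+C\ell$, and the derivatives of $\gamma$ add at most $1/L$ to this rate. The Gronwall lemma concludes the proof.
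\end{proof}

\subsubsection*{The iteration}
For $W=(\theta^1,v^1,\eta,\theta^2,J^1)$ we put $\langle W\rangle_M=[\theta^1,v^1,\theta^2]_M+\|(\eta,J^1)\|_M$. We define $\cT W$ by solving \eqref{outer}, \eqref{eta}, \eqref{inner} and \eqref{J1} in this order. Each right-hand side is evaluated with the new values of the unknowns already updated, and with the old values of the others. We claim that, if $\langle W\rangle_M,\langle\wt W\rangle_M\le w^{1/2}$, then
\begin{equation}\label{contr}
\langle\cT W\rangle_{M-10}\le Bw,\qquad\langle\cT W-\cT\wt W\rangle_{M-10}\le Bw^{1/2}\langle W-\wt W\rangle_M .
\end{equation}
Indeed, by \eqref{coef}, the coefficients $G,\bz,\br,b$ are convergent power series in $(\eta,\nabla'\eta)$ for the algebra norm $\|\cdot\|_{M-1}$. So the terms $F_i$ have size $Bw$ and Lipschitz constant $Bw^{1/2}$, while the terms $E_i$ have size and Lipschitz constant $B$. Lemma \ref{lem:outer} gives \eqref{contr} for $(\theta^1,v^1)$, and then \eqref{eta} gives it for $\eta$. On the right-hand side of \eqref{inner}, the first term is quadratic. Every other term has a factor $v^1$, $\nabla'\theta^1$, $b-b^0$ or $\br'-\nabla'f$. These factors have already been updated, and by \eqref{model} and \eqref{b0} they obey \eqref{contr} on $\cB$. The same is then true of
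\[
v'-v^0=(v^1)'-\theta^2b-\theta^0(b-b^0).
\]
Lemma \ref{lem:transport} completes the proof of \eqref{contr}.

Let $W_j=\cT^j0$. From now on $W=W_K$, and $q$ is the pressure of the last outer problem. By \eqref{contr},
\begin{equation}\label{Wsize}
\langle W\rangle_{2K}\le Bw,\qquad\langle W-W_1\rangle_{2K}\le Bw^{3/2},\qquad\langle W-W_{K-1}\rangle_{2K}\le w^{K/3}.
\end{equation}
Hence $\pa_\tau\eta=V$ holds exactly, and the other equations in \eqref{fol1}--\eqref{fol2} hold up to errors of size $Bw^{K/3}$ in the norm $[\cdot]_{2K-2}$. The error in the last equation of \eqref{fol1} is $\dv'$ of a field of that size. By \eqref{eta}, $\pa_aY-J$ vanishes at $\tau=-L$, and its time derivative is a difference of two errors. Therefore
\begin{equation}\label{YJ}
\|\pa_aY-J\|_{2K-2}\le Bw^{K/3},\qquad C^{-1}\le\pa_aY\le C/\epsilon .
\end{equation}
Since $K\ge P$, all these errors are negligible compared with any fixed power of $h$.

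\subsection{III. The sign of the vertical derivative}

By \eqref{YJ}, $\Psi=X\circ\Phi$ is a diffeomorphism, with $|(\nabla\Psi)^{\pm1}|\le P^C$. We use it to regard functions of $(\tau,\xi',a)$ as functions of $(t,x)$, and from now on $\nabla$ acts on $x$. Our approximate solution is
\[
\wt\rho=\bar\rho+\theta,\qquad\wt u=\bar u+U,\qquad U=\vartheta\,(\nabla_\xi X\circ\Phi)\,\mathsf Nv .
\]
By Lemma \ref{lem:lead} and \eqref{Wsize}, the functions $\theta,v$ and their tangential derivatives of order at most two are $O(P^Ce^\tau)$. Hence
\begin{equation}\label{grad}
\nabla\wt\rho=\frac{\pa_a\theta}{\pa_aY}\,\cN+O(P^C),\qquad\cN:=\pa_aY\,\nabla a=\nabla y-\pa_s\eta\,\nabla s-\pa_z\eta\,\nabla z .
\end{equation}
The normal vector $\cN$ is $P^C$-Lipschitz in $(\tau,\xi',a)$ and in $(t,x)$, because $\pa_a\nabla'\eta=\nabla'\pa_aY$ and $\pa_\tau\nabla'\eta=\nabla'V$.

The first iterate $W_1$ does not depend on $K$. So we may estimate it with $K=1$, in which case $B=P^C$. Together with \eqref{Wsize}, this gives $|\nabla'\eta|\le P^Cw$. Let $\cB'$ be the $\frac12$-neighborhood of $\cB$. For the map $X^0$ we have $\nabla y=l+\beta n$. By \eqref{model}, there is thus an absolute constant $C_1$ such that $|\cN-l-\beta n|\le P^{C_1}w$ on $\cB'$. We choose $\beta=P^{C_1+2}w$. Since $l_3=0$ and $\vartheta\ge1/P$,
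\begin{equation}\label{tilt}
\cN_3=\beta\vartheta\,(1+O(1/P)),\qquad|\cN|=1+O(\beta)\qquad\text{on }\cB'.
\end{equation}

\begin{Lemme}\label{lem:sign}
We have $|\nabla\wt\rho|\le P^C$ outside $\cB'$, and $\pa_3\wt\rho\ge-P^C$ everywhere.
\end{Lemme}

\begin{proof}
The last two equations in \eqref{fol1} give $\pa_a\nabla'q,\ \pa_aV=O(P^Ce^\tau)$. The first one then gives $\pa_av'=-b\,\pa_a\theta+O(P^Ce^\tau)$. Differentiating the equation for $\theta$, we find
\[
(\pa_\tau+v'\cdot\nabla')\,\pa_a\theta=\gamma\,\pa_a\theta+O(P^Ce^\tau),\qquad
\gamma=b\cdot(\br'+\nabla'\theta)=\bar b\cdot\nabla'(r+\theta^0)+O(Bw).
\]
A trajectory of $v'$ stays within $Bw$ of the trajectory of $v^0$ which starts from the same point at $\tau=-L$. The latter either stays in $\cB$, where \eqref{b0} and \eqref{leadb} apply, or is at rest outside $\cB$, where \eqref{point} applies. In both cases $\exp\int_{\tau'}^\tau\gamma\le P^Ce^{\tau-\tau'}$.

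At $\tau=-L$ we have $\pa_a\theta=\pa_a\theta^0$. This function vanishes outside $\cB$, and it is at least $-P^Ce^{-L}/w$ by \eqref{leadb}. Thus $|\pa_a\theta|\le P^C$ outside $\cB'$, and $\pa_a\theta\ge-P^C/w$ everywhere. We conclude with \eqref{grad}, since $0<\cN_3\le P^Cw$ on $\cB'$.
\end{proof}

\subsection{IV. The exact solution}

We apply Lemma \ref{lem:comp} to $\Psi$, after dividing all lengths by $h$. This gives
\begin{equation}\label{phys}
\|\pa_x^\alpha(\theta,U,h\pa_t\theta)\|_{L^2\cap L^\infty}\le Be^\tau(B/h)^{|\alpha|},\qquad|\alpha|\le K+5,
\end{equation}
where the bound on the Eulerian time derivative comes from the transport equation. By Step II, $U$ is close to a divergence-free field and $U+\theta e_3$ is close to a gradient. Precisely,
\[
\|\pa_t\wt\rho+\wt u\cdot\nabla\wt\rho\|_{H^4}+\|U-\cU\theta\|_{H^4}\le h^{-C}w^{K/3}\le e^{-K}.
\]

Let $\Pi$ be a smooth Fourier cutoff at frequency $PB/h$, with $B$ as in \eqref{phys}. Then $\|(1-\Pi)(\theta,U,\pa_t\theta)\|_{H^5}\le e^{-K}$. We set $\hat\rho=\bar\rho+\Pi\theta$ and $\hat u=\cU\hat\rho$. These functions are within $Ce^{-K}$ of $\wt\rho$ and $\wt u$ in $H^4$. By the Bernstein inequality,
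\begin{equation}\label{hat1}
|(h\pa_x)^\alpha(\hat u,h\nabla\hat\rho)|\le B^{1+|\alpha|}\alpha!\qquad\text{for all }\alpha .
\end{equation}
The error $F=\pa_t\hat\rho+\hat u\cdot\nabla\hat\rho$ satisfies $\|F\|_{H^2}\le h^{-C}e^{-K}$ and $|F|_{h/B}\le h^{-C}$. Lemma \ref{lem:int} gives, with a larger $B$,
\begin{equation}\label{hat2}
|F|_{h/B}\le e^{-K/3}.
\end{equation}
Since $\pa_\tau\eta=V$, the map $\Psi$ conjugates the flow of $\wt u$ to the flow of $(v',0)$. We have $\int\|\nabla'v'\|_{L^\infty}d\tau\le C\log P$ and $|\pa_av'|\le P^C/h$. Using Lemma \ref{lem:flow} to pass from $\wt u$ to $\hat u$, we get
\begin{equation}\label{hat3}
|\nabla\hat X_{t,t'}|\le P^C(1+|t-t'|/h).
\end{equation}

Let $\nu=\cN/|\cN|$, and let $\rho$ be any density with $\|\rho-\wt\rho\|_{H^4}\le1$. The derivatives of $\rho$ and $\cU\rho$ in the directions orthogonal to $\nu$ are $O(P^C)$. By \eqref{hess}, the symmetric matrix $\nabla^2p$ is $O(P^C)$ on $\nu^\perp$ and has trace $-\pa_3\rho$. Hence
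\begin{equation}\label{rank}
\begin{gathered}
\nabla^2p=-\pa_3\rho\;\nu\otimes\nu+O(P^C),\\
|\nabla\rho\times\nu|+|\nabla u+(e_3-\nu_3\nu)\otimes\nabla\rho|\le P^C .
\end{gathered}
\end{equation}
Lemma \ref{lem:sign} now gives $\nabla^2p\le P^C$ and $E(\rho,I)\le P^{C_2}$, with $C_2$ absolute. \emph{This bound depends neither on $h$ nor on $K$.} We choose $K=\lceil P^{C_2+1}\rceil$.

By \eqref{hat1}--\eqref{hat3}, Proposition \ref{Prop:stab} applies to $\hat\rho$ on $I$, with $Q=h^{-2}$, $\phi=0$ and $\delta=e^{-K/3}$. It gives a solution $\rho^+$ with $\rho^+(0)=\hat\rho(0)$, which is $h^{-2C_0}$-controlled and satisfies
\[
|\rho^+-\hat\rho|_{h^{2C_0}}+\|\rho^+-\hat\rho\|_{H^4}\le e^{-K/6}.
\]
At $\tau=-L$, \eqref{phys} gives $|\Pi\theta|_{h^2}\le h^{-C}e^{-L}$. This proves (b).

Next, $U=-\theta^\inn(e_3-\nu_3\nu)+O(Bw)$, and $|\nu_3|\le2\beta$ on $\cB$. So $U+\theta e_3=O(Bw)$ everywhere. Also $\theta=O(Bw)$ outside $\Psi(\cB)$, which is a subset of $\{|x|\le P^3\}$ of measure at most $P^Cw$. This proves (c).

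\subsection{V. Conclusion of the proof of Proposition \ref{Prop:step}}

It remains to prove (a). We restrict to the short interval $-2hP^+\le t\le0$, and we note that $h(P^+)^6\le(w^+)^5\le w^5$. On this interval, Lemma \ref{lem:lead}, \eqref{Wsize} and \eqref{YJ} give
\begin{equation}\label{short}
\begin{gathered}
(h\pa_a)^j\theta=\kappa^{(j)}(a/h)\,\lambda(\xi')+O(Bw)\quad(j=1,2),\\
\pa_aY=1+O(Bw),\qquad h\,\pa_a^2Y=O(Bw).
\end{gathered}
\end{equation}
Hence, by \eqref{grad},
\begin{equation}\label{short2}
h\nabla\rho^+=\big(\kappa'(a/h)\lambda(\xi')+O(Bw)\big)\,\cN+O(hP^C).
\end{equation}

Let $\xi'_+=(s_+,z_+)$ be a maximum point of $\lambda\,\cN_3$ on the leaf $a=0$ at time $0$. By \eqref{tilt}, $\lambda(\xi_+')\ge1-C/P$. Since $\psi(s)\le(c-|s|)/(c-\epsilon)$ on $[-c,c]$, this forces $|s_+|\le2\epsilon$. Evaluating $\cN$ and $\lambda$ at this point, we define
\[
x^+=\Psi(0,\xi'_+,0),\qquad n^+=\frac{\cN}{|\cN|},\qquad H=\frac h{\lambda|\cN|}.
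\]
Then $\vartheta^+=n_3^+=(H/h)\max(\lambda\cN_3)\ge\beta\vartheta/2\ge w$. So the new window has length at most $w^{-3/2}$ in the new units, and it lies inside the short interval. Also $\rho^+(0,x^+)=f(s_+)+O(Bw)$, which is within $3\epsilon$ of $f(0)$. We now check the four properties of a layer.

\medskip\noindent\emph{(L1).} By \eqref{hat1} and \eqref{hat3}, $\hat\rho(Ht,x^++Hx)$ is $w^{-2}$-controlled on the new window. There $E\le1$, and by \eqref{hat2} the error is at most $e^{-K/4}$ in the norm $|\cdot|_{w^2}$. We apply Proposition \ref{Prop:stab} again. By uniqueness, the resulting solution is the rescaled $\rho^+$. It is therefore controlled by $w^{-2C_0}=P^+$.

\medskip\noindent\emph{(L2).} On the support of $\kappa'(a/h)$, the function $\cN_3$ differs from its value at $a=\tau=0$ by at most $h(P^+)^2$. Thus \eqref{short2}, \eqref{tilt} and the choice of $\xi'_+$ give $H\pa_3\rho^+\le\vartheta^+(1+Bw)$ on $\cB'$. Outside $\cB'$ this bound follows from Lemma \ref{lem:sign}. We conclude with \eqref{rank}, since $Bw\le1/L^+$.

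\medskip\noindent\emph{(L3).} For $|x-x^+|\le H(P^+)^4$ we have $|\nu-n^+|\le h(P^+)^5$ and $H|\nabla\rho^+|\le P^C$. By \eqref{rank}, the rescaled quantity in (L3) is at most $h(P^+)^6\le(w^+)^5$.

\medskip\noindent\emph{(L4).} At time $0$ and at the point $x^++Hsn^+$ with $|s|\le c-4\epsilon$, we have $|a|/h\le|s|(1+C/P)\le c-3\epsilon$. There $\kappa'=1$ and $\kappa''=0$. By \eqref{short} and \eqref{short2}, the new profile satisfies $|(f^+)'-1|+|(f^+)''|\le Bw\le1/L^+$.

\medskip
This completes the proof of Proposition \ref{Prop:step}.\qed

\section{Proof of Theorems \ref{Thm:main} and \ref{Thm:strat}}

Let $L_0$ be large, depending on $\delta$ and $N$. We put $L_{j+1}=L_j^+$, and we denote by $P_j,\epsilon_j,w_j$ the associated parameters. The sequence $\epsilon_j$ decreases geometrically, so we may assume $\sum_j\epsilon_j\le\delta/40$. We put $c_0=1$ and $c_{j+1}=c_j-4\epsilon_j$.

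\subsection{The first layer}
For Theorem \ref{Thm:strat} we take $\rho_0=x_3$, which is an $(L_0,1)$-layer with $n=e_3$.

For Theorem \ref{Thm:main}, choose an odd function $F_0\in C_c^\infty(\R)$ with
\[
F_0(s)=s\ \text{ on }[-1,1],\qquad|F_0'|\le1,\qquad|F_0|\le1+\delta/2,\qquad\int sF_0\,ds=0 .
\]
Let $F$ be its smooth truncation to frequencies at most $L_0$. Then $\|F-F_0\|_{C^2}\le1/(4L_0)$, and $\widehat F$ vanishes to third order at the origin. Let $\varphi$ be a Schwartz function on $\R^2$ with compact spectrum and $0\le\varphi\le\varphi(0)=1$. Consider the time-independent density $\bar\rho=F(x_3)\varphi(x_h/R)$, where $x_h=(x_1,x_2)$.

The horizontal and vertical components of the symbol of $\cU$ are bounded by $|k_h|/|k_3|$ and $|k_h|^2/k_3^2$. So, as $R\to\infty$,
\[
\|\bar u_h\|_{L^\infty}=O(R^{-1}),\qquad\|\bar u_3\|_{L^\infty}=O(R^{-2}),\qquad\|\bar u\cdot\nabla\bar\rho\|_{L^2}=O(R^{-1}).
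\]
All these functions have their spectrum in a ball of radius $CL_0$. For $R$ large, Proposition \ref{Prop:stab} applies on $[-L_0,0]$ with $Q=E=CL_0$. It gives a $P_0$-controlled solution $\rho_0$, with $\|\rho_0-\bar\rho\|_{H^4}\to0$ as $R\to\infty$. By \eqref{hess}, for $R$ large $\rho_0$ is an $(L_0,1)$-layer with $n=e_3$. Moreover $\rho_0(0,0)=0$ and $\|\rho_0\|_{L^\infty}\le1+3\delta/4$.

\subsection{The induction}
Let $t_0=-L_0$, $H_0=1$ and $x_0=0$. We construct solutions $\rho_j$ on $[t_0,0]$ such that $\rho_j(H_jt,x_j+H_jx)$ is an $(L_j,c_j)$-layer. We denote its window, in the original time, by $[t_j,0]$. For $j\ge1$ we also require that
\begin{equation}\label{ind}
\rho_j\ \text{is }e^{L_j^{1/4}}\text{-controlled},\qquad E(\rho_j,[t_0,0])\le L_j^{1/2},\qquad e^{-L_j^{1/4}}\le H_j\le2w_j^6 .
\end{equation}

The equation is invariant under $(t,x)\mapsto(H_jt,x_j+H_jx)$. So Proposition \ref{Prop:step} defines $\rho_{j+1}$ on $[t_j,0]$, together with $H_{j+1}=H_jH$ and $x_{j+1}=x_j+H_jx^+$. For $j=0$ this is the whole interval, and \eqref{ind} follows from (b).

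For $j\ge1$, we continue $\rho_{j+1}$ backward by applying Proposition \ref{Prop:stab} to $\rho_j$ on $[t_0,t_j]$, with $Q=\exp(2L_j^{1/4})$. By (b), the terminal perturbation satisfies $|\phi|_{1/Q}\le e^{-L_j/3}$, and by \eqref{ind} this is less than $(Qe^E)^{-C_0}$. We obtain
\begin{equation}\label{cauchy}
|\rho_{j+1}-\rho_j|_{\exp(-CL_j^{1/4})}+\|\rho_{j+1}-\rho_j\|_{H^4}\le e^{-L_j/6}\qquad\text{on }[t_0,t_j].
\end{equation}
On $[t_0,0]$, the solution $\rho_{j+1}$ is $\exp(CL_j^{1/4})$-controlled, and $E\le L_j^{1/2}+1+L_{j+1}^{1/4}$. This proves \eqref{ind} at rank $j+1$.

\subsection{Passing to the limit}
We have $|t_j|\le H_jP_j\to0$ and $|x_{j+1}-x_j|\le H_jP_j^3$, so $x_j$ converges to a point $x_*$. By \eqref{cauchy}, $\rho_j-\rho_0$ converges in $C([t_0,t];H^k)$ for all $t<0$ and all $k$. So the limit $\rho$ of the $\rho_j$ is a smooth solution on $[t_0,0)$. By (b) and \eqref{cauchy}, $\|(\rho-\rho_0)(t_0)\|_{H^{N+2}}\to0$ as $L_0\to\infty$. This gives the bounds on the initial data.

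\medskip\noindent\emph{Proof of (i).} By (c) and \eqref{cauchy}, we have $|\nabla p_{j+1}-\nabla p_j|\le w_j^{1/2}$ everywhere. Moreover $|\rho_{j+1}-\rho_j|\le w_j^{1/2}$ outside $[t_j,0]\times\{|x-x_j|\le H_jP_j^3\}$, and these sets shrink to $(0,x_*)$. The statements on continuity follow. In Theorem \ref{Thm:main}, both $\nabla p$ and the transported density are bounded, hence so is $u$. In Theorem \ref{Thm:strat}, the perturbation $\rho'=\rho-x_3$ satisfies $u=-\rho'e_3+O(1)$ and $(\pa_t+u\cdot\nabla)\rho'=-u_3=\rho'+O(1)$. So $\rho'$ and $u$ are bounded.

\medskip\noindent\emph{Proof of (ii).} By (a), $|\rho_j(0,x_j)|\le\delta/10$, and we have $c_j\ge1-\delta/10$. By (L3) and (L4), each of the two sets
\[
\{x:\ |x-x_j|\le H_j,\ \pm\rho_j(0,x)\ge1-\delta/2\}
\]
has measure at least $c(\delta)H_j^3$, with $c(\delta)>0$. By (c), $|\rho(0)-\rho_j(0)|\le2w_j^{1/2}$ outside a set of measure at most $2w_j^{1/2}H_j^3$. Therefore $\rho(0,\cdot)$ takes values above $1-\delta$ and values below $-1+\delta$ in every punctured ball around $x_*$. It is continuous on this connected set, so it takes all the values in between.

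\medskip\noindent\emph{Proof of (iii).} Let $|\lambda|\le1-\delta$. By the previous argument and continuity in time, there are points $(t^i,y^i)\to(0,x_*)$ with $t^i<0$ and $\rho(t^i,y^i)=\lambda$. The trajectories through these points are uniformly Lipschitz, because $u$ is bounded. A subsequence converges to a trajectory on $[t_0,0)$ which carries the density $\lambda$ and tends to $x_*$.

\medskip
Translating the time by $T=L_0$ proves both theorems.\qed

\appendix
\section{Toolbox}\label{sec:tool}

\begin{Lemme}[Compositions and inverses]\label{lem:comp}
Let $\nabla\Psi\in\cA_M(Q)$. If $F\in\cA_M(Q)$, then $F\circ\Psi\in\cA_M(Q^C)$. If $\Psi$ is a diffeomorphism with $|(\nabla\Psi)^{-1}|\le Q$, then $\nabla(\Psi^{-1})\in\cA_M(Q^C)$, and
\[
\|F\circ\Psi\|_{\sigma Q^{-C},M,L^q}\le Q^C\|F\|_{\sigma,M,L^q}\qquad(\sigma\le1,\ q=2,\infty).
\]
The constants do not depend on $M$.
\end{Lemme}

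\begin{proof}
The Taylor series of $F\circ\Psi$ is majorized by the composition of the Taylor series of $F$ and $\Psi$. The nonconstant part of the latter is at most $\sigma$ at radius $\sigma Q^{-C}$. This gives both statements on compositions. For the inverse, replace $\Psi$ by its Taylor polynomial of degree $M+1$ at a given point. This polynomial has a holomorphic inverse on a ball of radius $Q^{-C}$, and the Cauchy estimates apply.
\end{proof}

\begin{Lemme}[Flows]\label{lem:flow}
Let $X$ be the flow of $u$ on an interval of length at most $Q$, and assume that $|\nabla X_{t,t'}|\le Q$.
\begin{enumerate}
\item If $\nabla u\in\cA(Q)$, then $\nabla X_{t,t'}\in\cA(Q^C)$. For this conclusion at one point, the assumption is only needed along the corresponding trajectory, and in the corresponding direction of time.
\item If $\|\nabla u\|_{C^1}\le Q$ and $\|u^*-u\|_{C^1}\le\delta\le Q^{-C}$, then the flow of $u^*$ satisfies $\|X^*_{t,t'}-X_{t,t'}\|_{C^1}\le Q^C\delta$.
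\end{enumerate}
\end{Lemme}

\begin{proof}
In case (1), $u$ is holomorphic in a strip of width $Q^{-C}$. By variation of constants, the deviation $\zeta$ of a complex trajectory from the real one satisfies $|\zeta(t)|\le Q|\zeta(t')|+Q^C|\int_{t'}^t|\zeta|^2|$. So $|\zeta(t)|\le2Q|\zeta(t')|$ when $|\zeta(t')|\le Q^{-C}$, and the Cauchy estimates apply. In case (2), the same formula gives $|X^*-X|\le Q^C\delta$. Applying it to the equation for the gradient gives $|\nabla X^*-\nabla X|\le Q^C\delta$.
\end{proof}

\begin{Lemme}[Interpolation]\label{lem:int}
We have $|F|_{\sigma/4}\le8\|F\|_{H^2}^{1/2}|F|_\sigma^{1/2}$. Moreover, if $F\in\cA(P^C)$ and $|F|\le\delta^2$ on a ball of radius $1$, then $F/\delta$ is tame at its center.
\end{Lemme}

\begin{proof}
The first claim follows from $\|\pa^\alpha F\|_{H^2}^2\le\|F\|_{H^2}\|\pa^{2\alpha}F\|_{H^2}$ and $(2\alpha)!\le4^{|\alpha|}\alpha!^2$. For the second, multiply $F$ by a Gevrey cutoff and use $\|\pa^\alpha F\|_{L^\infty}^2\le C\|F\|_{L^2}\|\pa^{2\alpha}F\|_{H^4}$.
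\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, \emph{Extending the C\'ordoba--Mart\'inez-Zoroa IPM blow-up to uniformly space-time smooth forcing}, arXiv:2609.16470.

\bibitem{BMN} S. A. Banihashemi, S. Mohammadkhani and H. Q. Nguyen, \emph{Sharp stability and instability of stratified steady states for the incompressible porous media equation}, arXiv:2609.37397.

\bibitem{BCM} R. Bianchini, D. C\'ordoba and L. Mart\'inez-Zoroa, \emph{Non existence and strong ill-posedness in $H^2$ for the stable IPM equation}, arXiv:2410.01297.

\bibitem{BCP} R. Bianchini, T. Crin-Barat and M. Paicu, \emph{Relaxation approximation and asymptotic stability of stratified solutions to the IPM equation}, Arch. Ration. Mech. Anal. 248 (2024); arXiv:2210.02118.

\bibitem{BCSW} R. Bianchini, T. Crin-Barat, L.-Y. Shou and S. Wang, \emph{Sharp asymptotic stability of the IPM equation in $\R^2$ via isopycnal coordinates}, arXiv:2611.06241.

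\bibitem{BJPW} R. Bianchini, M. J. Jo, J. Park and S. Wang, \emph{Sharp asymptotic stability of the incompressible porous media equation}, arXiv:2505.05165.

\bibitem{CF} D. C\'ordoba and C. Fefferman, \emph{Scalars convected by a two-dimensional incompressible flow}, Comm. Pure Appl. Math. 55 (2002).

\bibitem{CFL} D. C\'ordoba, C. Fefferman and R. de la Llave, \emph{On squirt singularities in hydrodynamics}, SIAM J. Math. Anal. 36 (2004).

\bibitem{CG} D. C\'ordoba and F. Gancedo, \emph{Absence of squirt singularities for the multi-phase Muskat problem}, Comm. Math. Phys. 299 (2010).

\bibitem{CGO} D. C\'ordoba, F. Gancedo and R. Orive, \emph{Analytical behavior of two-dimensional incompressible flow in porous media}, J. Math. Phys. 48 (2007), 065206.

\bibitem{CMZ} D. C\'ordoba and L. Mart\'inez-Zoroa, \emph{Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source}, arXiv:2410.22920.

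\bibitem{Dai} M. Dai, \emph{Finite-time blowup for 2D unforced IPM}, arXiv:2610.06712.

\bibitem{Elgindi} T. M. Elgindi, \emph{On the asymptotic stability of stationary solutions of the inviscid incompressible porous medium equation}, Arch. Ration. Mech. Anal. 225 (2017).

\bibitem{KY} A. Kiselev and Y. Yao, \emph{Small scale formations in the incompressible porous media equation}, Arch. Ration. Mech. Anal. 247 (2023).

\bibitem{LiLi} S. Li and Y. Li, \emph{Sharp asymptotic stability of the incompressible porous medium equation on the whole plane}, arXiv:2611.14130.

\bibitem{MO} G. Menon and F. Otto, \emph{Dynamic scaling in miscible viscous fingering}, Comm. Math. Phys. 257 (2005).

\bibitem{OpenAI} OpenAI, preprint on finite-time blowup for the unforced three-dimensional Euler equations (2026), as described in \cite{Dai,Zheng}.

\bibitem{Wooding} R. A. Wooding, \emph{Growth of fingers at an unstable diffusing interface in a porous medium or Hele-Shaw cell}, J. Fluid Mech. 39 (1969).

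\bibitem{Zheng} F. Zheng, \emph{Finite-time blowup of the IPM equation from smooth initial data without forcing}, arXiv:2610.06544.

\end{thebibliography}

\end{document}
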